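# A Variational Approach to Volume Estimation with Almost Linearly Many Separation Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear function can be minimized over a convex body in $\mathbb R^n$ with nearly linearly many calls to a separation oracle. For the volume, the best known general bound is cubic, even if only its $n$-th root is required up to a constant factor. This paper shows that the $n$-th root of the volume of an arbitrary convex body can be estimated to any fixed relative accuracy with $n^{1+o(1)}$ separation queries, and that $\Omega(n)$ queries are necessary. The body is not assumed to be symmetric, centered or rounded. The algorithm minimizes a free energy by nested Langevin iterations, while learning a metric and a translation from the cuts that it receives. As consequences, we obtain an $n^{2+o(1)}$ bound for membership queries and an almost linear bound for estimating log-concave integrals on the same scale.

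## 1 Introduction

This paper determines, up to a subpolynomial factor, how many separation queries are needed to estimate the volume radius
$$\operatorname{vrad}(K)=\bigl(\operatorname{vol}K/\operatorname{vol}B\bigr)^{1/n}$$
of a convex body $K\subset\mathbb R^n$. Here $B$ is the Euclidean unit ball. As usual, we are given numbers $r,R$ with $rB\subset K\subset RB$. A *separation query* at $x$ either reports that $x\in K$ or returns $v\neq0$ such that $\langle v,y\rangle\le\langle v,x\rangle$ for all $y\in K$. We count queries, and do not restrict the computation between them.

For an absolute constant $C$, set
$$L=\log\frac{10nR}{r},\qquad \mathsf T(n,x)=n\exp\Bigl(C\sqrt{\log n\,\log x}+C\log x\Bigr).\tag{1.1}$$
Our main result, Theorem 4.1, estimates $\operatorname{vrad}(K)$ within a factor $e^{\varepsilon}$ using $\mathsf T(n,L/\varepsilon)$ queries. This is $n^{1+o(1)}$ whenever $\log(R/r)$ and $1/\varepsilon$ are $n^{o(1)}$. Proposition 4.2 shows that the exponent $1$ cannot be lowered, even for polynomial approximation factors.

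Standard volume algorithms first locate the centroid and the covariance of $K$, using at least $n$ random points. Our budget allows only $n^{o(1)}$ runs of a sampler, and this creates two difficulties. First, the metric in which the sampler moves has to be learned during the run, so it is correlated with the sample. We deal with this by nesting Langevin iterations at several scales, each with a frozen metric. Second, changing the metric is harmless only for sets that are roughly symmetric about the origin, whereas the given origin may be far from the bulk of $K$. We therefore write the sample as $b+z$. The fluctuation $z$ is compared with a roughly symmetric set, and the translation $b$ is learned by exponential weights. A convexity property of Minkowski sums shows that repeating this step produces a good center at a geometric rate.

### 1.1 Related Work

Deterministic algorithms with polynomially many queries cannot approximate the volume radius within a factor $o(\sqrt{n/\log n})$ [2]. Randomized polynomial algorithms for the volume begin with Dyer, Frieze and Kannan [9]; see also [12]. Gaussian cooling [3] uses $\widetilde O(n^3)$ membership queries for well-rounded bodies, and the rounding algorithm of Liu, Peng, Stepin and Tang [16] extends this bound to all bodies. These algorithms approximate the volume itself, which is a harder task than ours. To our knowledge, however, no better bound was available for the volume radius of a general body, with either oracle. Nearly quadratic membership lower bounds for the volume are proved in [21, 26].

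Sampling a nearly isotropic body takes $\widetilde O(n^{5/2})$ membership queries [13]. Separation oracles have been used to implement the proximal sampler [14], at a cost of $\widetilde O(n)$ queries per step [5]. Much smaller bounds for sampling [20] and for normalizing constants [10] hold for smooth, well-conditioned potentials, an assumption that fails for convex bodies.

Our proof uses several known techniques. The analysis of one Langevin loop follows Durmus, Majewski and Miasojedow [8]. The inequality passed between loops is a version of the inexact oracles of [6]. Metrics built from outer products of gradients, and their determinant bound, come from online optimization [7, 11]; see [24] for their use in Langevin samplers. Exponential weights over a continuum go back to Cover [4]. The final annealing step is a coarse form of Gaussian cooling [3], and the lower bound hides directions in the manner of [19].

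### 1.2 Outline and Main Contributions

- Section 2 introduces a sampler that competes, in free energy, with every translate of every roughly symmetric set that fits inside the body. It uses almost linearly many queries and needs no rounding or warm start.
- Section 3 uses the sampler to find a point about which an arbitrary convex body is roughly symmetric, up to a factor $e^{\varepsilon n}$ in volume.
- Section 4 proves the upper and lower bounds for the volume radius, and treats membership oracles and log-concave integrals.
- Section 5 lists questions that remain open.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\mathcal N(u,\Sigma)$ for a Gaussian measure, $\gamma_s=\mathcal N(0,s^2I)$ and $\gamma=\gamma_1$. The Kullback–Leibler divergence is $d_{\rm KL}$ and the quadratic Wasserstein distance is $W_2$. In their arguments a random vector stands for its law. Logarithms are natural, and the constant in (1.1) may change between statements.

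## 2 Variational Sampling with a Free Translation

Subsection 2.1 formulates the sampling problem and recalls the inequalities that we need. The algorithm is given in Subsection 2.2 and analyzed in Subsection 2.3.

### 2.1 Setting and Background

In this section $\mathcal K\subset\mathbb R^N$, $N\ge2$, is a convex body with $rB\subset\mathcal K\subset RB$. We fix a linear subspace $\mathcal W$ and parameters $A\ge1$, $0<\delta\le1/10$ and $0<s\le R$.

A *gap query* at $x$ either accepts, in which case $x\in(1+2\delta)\mathcal K$, or returns a *cut* $a$ satisfying
$$\langle a,x\rangle=1+\delta,\qquad \langle a,y\rangle\le1\quad\text{for all }y\in\mathcal K.\tag{2.1}$$
One separation query at $x/(1+\delta)$ implements a gap query, with $a=(1+\delta)v/\langle v,x\rangle$. Every cut has $|a|\le1/r$.

A pair $(b^*,Y)$ is *admissible* if $b^*\in\mathcal W$, the set $Y$ is measurable with positive volume, and
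$$b^*+Y\subset\mathcal K,\qquad Y\subset A(\mathcal K\cap-\mathcal K).$$
In that case $|b^*|\le2AR$, and $|\langle a,y\rangle|\le A$ for every cut $a$ and every $y\in Y$. We seek random $b\in\mathcal W$ and $z$ such that $b+z$ is almost always accepted and $d_{\rm KL}(z\,\|\,\gamma_s)$ is not much larger than $-\log\gamma_s(Y)$. The algorithm does not know the pair.

We use four standard facts.

**(F1)** The Gibbs variational inequality: $\mathbb E_\mu\Psi\le d_{\rm KL}(\mu\|\pi)+\log\mathbb E_\pi e^\Psi$, with equality for $d\mu\propto e^\Psi d\pi$.

**(F2)** Talagrand's inequality [23]: $W_2^2(\mu,\gamma)\le2d_{\rm KL}(\mu\|\gamma)$. In particular, $\mathbb E_\mu|w|^2\le2N+4d_{\rm KL}(\mu\|\gamma)$.

**(F3)** Let $\mu,\nu$ have finite second moments. Let $\mu_h$ be the law of $e^{-h}w+\sqrt{1-e^{-2h}}\,\xi$ for independent $w\sim\mu$ and $\xi\sim\gamma$. Then
$$W_2^2(\mu_h,\nu)\le W_2^2(\mu,\nu)+2h\bigl(d_{\rm KL}(\nu\|\gamma)-d_{\rm KL}(\mu_h\|\gamma)\bigr).$$
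This is the integrated evolution variational inequality for the Ornstein–Uhlenbeck flow [1, Chapter 11].

**(F4)** A centered log-concave real random variable $X$ with variance $\sigma^2>0$ has density at most $1/\sigma$, and $\mathbb P(X\le0)\ge1/e$ [17, Section 5].

### 2.2 The Nested Langevin Scheme

The scheme has levels $0,\dots,J$, whose scales increase by a factor $\Lambda$. Put
$$Q=\frac A\delta\log\frac{10NR}r,\qquad J=1+\Bigl\lceil\sqrt{\log N/\log Q}\Bigr\rceil,\qquad \Lambda=(NQ^{20})^{1/(J-1)}.$$
Then $Q\ge29$ and $\Lambda\ge2$. The remaining parameters are
$$\tau_j=\frac{\delta^5\Lambda^j}{4N},\qquad\beta=\frac N{\delta^2},\qquad\eta=\frac{\delta^3}{10^6A^2},\qquad\alpha=\frac\delta{10J},$$
$$h=\frac\alpha{16\Lambda},\qquad\theta=\alpha h,\qquad\kappa=\frac1h\Bigl(\frac{e^h}{1-\theta}-1\Bigr).$$
Note that $\kappa^2\le2$ and $\theta\le1/(2\Lambda)$.

All levels share a matrix $H$ and a probability measure $\rho$ on $\mathcal W$. A call $\mathrm{Sample}_j(u)$ has the *reference Gaussian* $\mathcal N(u,\tau_jH^{-1})$, with $H$ read at the start of the call. It returns a point $z$, a translation $b$, a rejection indicator $\chi\in\{0,1\}$, and a vector $g$ that serves as a gradient with respect to $u$.

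#### 2.2.1 Updating the Metric and the Translation

Only level $0$ queries the oracle. It draws $z$ from its reference Gaussian, takes $b$ to be the mean of $\rho$, and queries $b+z$. A returned cut is *long* if $a^\top H^{-1}a>1$, and *short* otherwise. Long and short cuts trigger, respectively, the updates
$$H\leftarrow H+aa^\top,\qquad\qquad \rho(dv)\leftarrow\text{const}\cdot e^{\eta\min\{\langle a,b-v\rangle,\,3A\}}\rho(dv).\tag{2.2}$$
The second update preserves log-concavity.

#### 2.2.2 Updating the Reference Gaussian

A calling loop works with an earlier value $\bar H\preceq H$ of the metric. It asks level $j$ for the reference $\mathcal N(u,\bar\Sigma)$, where $\bar\Sigma=\tau_j\bar H^{-1}$. Let
$$\Sigma=\tau_jH^{-1},\qquad u^+=\Sigma\bar\Sigma^{-1}u,\qquad D=\bar\Sigma^{-1}-\bar\Sigma^{-1}\Sigma\bar\Sigma^{-1}.$$
Then $0\preceq D\preceq\bar\Sigma^{-1}$. Completing the square gives
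$$e^{-x^\top(H-\bar H)x/(2\tau_j)}\,\mathcal N(u,\bar\Sigma)(dx)=e^{-q(u)}\,\mathcal N(u^+,\Sigma)(dx),\tag{2.3}$$
where $q(u)=\frac12u^\top Du+\frac12\log(\det\bar\Sigma/\det\Sigma)\ge0$.

The routine $\mathrm{Refresh}_j(u,\bar H)$ computes these quantities and obtains $(z,b,\chi,g^+)$ from $\mathrm{Sample}_j(u^+)$. It returns $(z,b,\chi,g)$ with
$$g=\bar\Sigma^{-1}\Sigma g^++Du.$$

> **Algorithm 2.1 (Nested Langevin scheme)**
>
> **Initialize** $H=(\tau_J/s^2)I$, and $\rho$ uniform on $\mathcal W\cap 3ARB$. **Output** $\mathrm{Sample}_J(0)$.
>
> $\mathrm{Sample}_0(u)$:
> 1. Draw $z\sim\mathcal N(u,\tau_0H^{-1})$, let $b$ be the mean of $\rho$, and make a gap query at $b+z$.
> 2. If it accepts, set $\chi=0$. Otherwise set $\chi=1$ and apply (2.2).
> 3. Set $g=\beta a$ if a short cut with $\langle a,b\rangle\le A+2$ was returned, and $g=0$ otherwise. Return $(z,b,\chi,g)$.
>
> $\mathrm{Sample}_j(u)$ for $j\ge1$: Freeze $\bar H=H$, set $S=((\tau_j-\tau_{j-1})\bar H^{-1})^{1/2}$, and draw $w_0\sim\gamma$. For $t=0,1,\dots$:
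> 1. Obtain $(z_t,b_t,\chi_t,g_t)$ from $\mathrm{Refresh}_{j-1}(u+Sw_t,\bar H)$.
> 2. With probability $\theta$, stop and return $(z_t,b_t,\chi_t,-\kappa S^{-1}w_t)$.
> 3. Set $w_{t+1}=e^{-h}(w_t-hSg_t)+\sqrt{1-e^{-2h}}\,\xi_t$, with a fresh $\xi_t\sim\gamma$.

The stopping decisions are independent of everything else. Hence a call at level $j$ makes $\theta^{-j}$ queries in expectation.

### 2.3 Convergence of the Nested Scheme

Fix an admissible pair $(b^*,Y)$. For any call, let $k$ be the number of long cuts found during it, and define its *regret* by
$$\mathcal R=\sum_{\text{short cuts in the call}}\min\{\langle a,b-b^*\rangle,3A\}.$$
Each term uses the translation $b$ at which that cut was obtained. We first bound these two quantities over the whole run.

**Lemma 2.1.** *If Algorithm 2.1 makes $T$ queries, then*
$$k\le10N\log\frac{10R}r,\qquad \mathcal R\le\frac N\eta\log\frac{3AR}{\eta r}+5\cdot10^4A^2\eta\,T.$$

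*Proof.* Each long cut at least doubles $\det H$ and adds at most $r^{-2}$ to its trace. Since $\tau_J\ge1$ and $s\le R$, the arithmetic–geometric mean inequality gives $2^{k/N}\le1+(k/N)(R/r)^2$. This implies the first bound.

For the second, let $X$ be centered and log-concave with variance $\sigma^2$. We claim that
$$\mathbb E\,e^{\eta\min\{X,3A\}}\le e^{4\cdot10^4\eta^2A^2}.\tag{2.4}$$
If $\sigma\le200A$, this follows from $e^x\le1+x+x^2$ for $x\le1$. Otherwise (F4) gives $\mathbb P(X\le-20A)\ge1/e-1/10>1/4$. The left side is then at most $\frac34e^{3\eta A}+\frac14e^{-20\eta A}$, which is at most $1$ because $\eta A\le1/100$.

Under the current $\rho$, the variable $\langle a,b-v\rangle$ is centered and log-concave. Thus (2.4) bounds each normalizing integral in (2.2). The product of these integrals equals the integral, under the initial $\rho$, of the product of all the exponential factors. Restrict that integral to $|v-b^*|\le\eta r$. There each minimum differs from its value at $b^*$ by at most $\eta$, so
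$$\Bigl(\frac{\eta r}{3AR}\Bigr)^Ne^{\eta(\mathcal R-\eta T)}\le e^{4\cdot10^4\eta^2A^2T}.$$
Taking logarithms finishes the proof. ∎

Define the free energy
$$V_\Sigma(u)=-\log\mathcal N(u,\Sigma)(Y)\ge0,$$
and the constants
$$e_j=\delta N/8+j\alpha N,\qquad d_j=2\Lambda A^2/\tau_j.$$
The next proposition says that each call supplies an approximate affine minorant of the free energy. The minorant is valid on all of $\mathbb R^N$, which is what makes the errors add across levels.

**Proposition 2.2.** *Condition on the history before a call $\mathrm{Sample}_j(u)$, and let $\Sigma$ be its reference covariance. There is a finite number $U$, determined by this history, such that*
$$d_{\rm KL}\bigl(z\,\|\,\mathcal N(u,\Sigma)\bigr)+\frac N\delta\,\mathbb E\chi\le U,\tag{2.5}$$
$$\mathbb E\,g^\top\Sigma g\le16(U+N),\tag{2.6}$$
*and, for every $u'\in\mathbb R^N$,*
$$(1-j\alpha)U+\langle\mathbb Eg,u'-u\rangle\le(1+j\alpha)V_\Sigma(u')+e_j+d_j\,\mathbb Ek+\theta^j\beta\,\mathbb E\mathcal R.\tag{2.7}$$
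*The same holds for $\mathrm{Refresh}_j(u,\bar H)$ with three changes: $\Sigma$ becomes $\bar\Sigma$, the constant $16$ becomes $32$, and $\bar kA^2/\tau_j$ is added to the right side of (2.7). Here $\bar k$ is the number of cuts in $H-\bar H$ at the start of the call.*

*Proof.* We argue by induction on $j$.

*Step 1: level zero.* Take $U=(N/\delta)\mathbb E\chi$. Then (2.5) is an equality, and (2.6) follows from $g^\top\Sigma g\le\beta^2\tau_0=\delta N/4$. We claim that for every outcome and every $y\in Y$,
$$\frac N\delta\chi\le\langle g,z-y\rangle+\frac N\delta k+\beta\mathcal R.\tag{2.8}$$
This is clear if the query accepts or the cut is long. For a short cut with $\langle a,b\rangle\le A+2$, equation (2.1) gives
$$\frac N\delta=\beta\delta=\langle g,z-y\rangle+\beta\bigl(\langle a,b+y\rangle-1\bigr).$$
The last bracket is at most $\langle a,b-b^*\rangle$, because $b^*+y\in\mathcal K$. It is also at most $2A+1\le3A$. For a short cut with $\langle a,b\rangle>A+2$, we use $\langle a,b^*\rangle\le1+A$ to get $\mathcal R\ge1\ge\delta$. This proves (2.8).

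Now let $y$ have the law $\mathcal N(u',\Sigma)$ conditioned on $Y$. By (F2) it can be coupled with $z$ so that $\omega=(z-u)-(y-u')$ satisfies $\mathbb E\,\omega^\top\Sigma^{-1}\omega\le2V_\Sigma(u')$. Hence
$$\mathbb E\langle g,z-y\rangle=\langle\mathbb Eg,u-u'\rangle+\mathbb E\langle g,\omega\rangle\le\langle\mathbb Eg,u-u'\rangle+\frac{\delta N}8+V_\Sigma(u').$$
Since $N/\delta\le d_0$, we obtain (2.7).

*Step 2: from $\mathrm{Sample}_j$ to $\mathrm{Refresh}_j$.* Let $U^+$ be the number attached to $\mathrm{Sample}_j(u^+)$, and set $U=U^++q(u)$. By (2.3),
$$d_{\rm KL}\bigl(z\|\mathcal N(u,\bar\Sigma)\bigr)\le d_{\rm KL}\bigl(z\|\mathcal N(u^+,\Sigma)\bigr)+q(u),$$
which gives (2.5). The relations $\Sigma\bar\Sigma^{-1}\Sigma\preceq\Sigma$ and $D\bar\Sigma D\preceq D$ give
$$\mathbb E\,g^\top\bar\Sigma g\le2\,\mathbb E\,(g^+)^\top\Sigma g^++4q(u)\le32(U+N).$$
For $y\in Y$ we have $y^\top(H-\bar H)y\le\bar kA^2$. Integrating (2.3) over $Y$, with $u'$ in place of $u$, therefore yields
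$$V_\Sigma\bigl((u')^+\bigr)+q(u')\le V_{\bar\Sigma}(u')+\frac{\bar kA^2}{2\tau_j}.\tag{2.9}$$
Apply (2.7) for $\mathrm{Sample}_j(u^+)$ at the point $(u')^+$, and add the convexity inequality $q(u)+\langle Du,u'-u\rangle\le q(u')$. The two linear terms add up to $\langle\mathbb Eg,u'-u\rangle$. Since $q\ge0$ and $j\alpha\le1$, inequality (2.9) gives the required version of (2.7).

*Step 3: from $\mathrm{Refresh}_{j-1}$ to $\mathrm{Sample}_j$.* Imagine that the loop runs forever, and that its output is read at an independent time with law $p_t=\theta(1-\theta)^t$. Let $U_t,k_t,\mathcal R_t$ belong to the $t$-th inner call. Its reference covariance is $\Sigma'=\Sigma/\Lambda$, and $S^2+\Sigma'=\Sigma$. Put
$$G_t=Sg_t,\qquad \mathcal D_t=d_{\rm KL}(w_t\|\gamma),\qquad U=\sum_{t\ge0}p_t\bigl(\mathbb EU_t+\mathcal D_t\bigr).$$
We check below that $U$ is finite.

Compare the law of $(w_t,z_t)$ with $\gamma(dw)\,\mathcal N(u+Sw,\Sigma')(dz)$, whose second marginal is $\mathcal N(u,\Sigma)$. The chain rule, data processing and convexity of $d_{\rm KL}$ give
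$$d_{\rm KL}\bigl(z_t\|\mathcal N(u,\Sigma)\bigr)+\frac N\delta\mathbb E\chi_t\le\mathcal D_t+\mathbb EU_t.$$
Averaging over $t$ proves (2.5). By (F2),
$$\mathbb E\,g^\top\Sigma g=\frac{\kappa^2}{1-1/\Lambda}\sum_tp_t\,\mathbb E|w_t|^2\le4(2N+4U),$$
which proves (2.6).

To prove (2.7), let $\nu(dw)\propto e^{-V_{\Sigma'}(u'+Sw)}\gamma(dw)$. The normalizing constant is $e^{-V_\Sigma(u')}$, so
$$V_\Sigma(u')=\mathbb E_\nu V_{\Sigma'}(u'+Sw)+d_{\rm KL}(\nu\|\gamma).\tag{2.10}$$
Let $w_t'\sim\nu$ be optimally coupled with $w_t$, and conditionally independent of the run given $w_t$. Write $\ell_t=W_2^2(w_t,\nu)$. The induction hypothesis at the point $u'+Sw_t'$ gives
$$\begin{aligned}
&(1-(j-1)\alpha)\,\mathbb EU_t+\mathbb E\langle G_t,w_t'-w_t\rangle+\langle\mathbb Eg_t,u'-u\rangle\\
&\quad\le(1+(j-1)\alpha)\,\mathbb E_\nu V_{\Sigma'}(u'+Sw)+e_{j-1}+d_{j-1}\mathbb Ek_t+\theta^{j-1}\beta\,\mathbb E\mathcal R_t+\frac{A^2}{\tau_{j-1}}\sum_{i<t}\mathbb Ek_i.
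\end{aligned}\tag{2.11}$$
It also gives $\frac h2\mathbb E|G_t|^2\le16h\Lambda(\mathbb EU_t+N)=\alpha(\mathbb EU_t+N)$. Apply (F3) to the law of $w_t-hG_t$, and bound its distance to $\nu$ using $w_t'$. We get
$$\mathcal D_{t+1}+\mathbb E\langle G_t,w_t-w_t'\rangle\le d_{\rm KL}(\nu\|\gamma)+\frac{\ell_t-\ell_{t+1}}{2h}+\alpha(\mathbb EU_t+N).\tag{2.12}$$

Add (2.11) and (2.12), so that the terms in $G_t$ cancel, and sum with weights $p_t$. The weights decrease and $w_0\sim\gamma$. Therefore
$$\sum_tp_t\mathcal D_{t+1}\ge\sum_tp_t\mathcal D_t,\qquad \sum_tp_t\frac{\ell_t-\ell_{t+1}}{2h}\le\frac{\theta\ell_0}{2h}\le\alpha\,d_{\rm KL}(\nu\|\gamma).$$

These sums are legitimate. By Lemma 2.1, $H$ stays in a compact set of positive definite matrices. The induction hypothesis, evaluated at the input of the inner call, then bounds $U_t$ by a constant multiple of $1+|w_t|^2$. By induction on $t$, each term above is finite. Summing over finitely many $t$ with $u'=u$ bounds the partial sums of $U$ uniformly. Thus $U<\infty$, and the series of $p_t\mathbb E|w_t|^2$ and $p_t\mathbb E|G_t|^2$ converge as well.

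Iteration $t$ is executed with probability $p_t/\theta$, so
$$\sum_tp_t\mathbb Ek_t=\theta\,\mathbb Ek,\qquad\sum_tp_t\mathbb E\mathcal R_t=\theta\,\mathbb E\mathcal R,\qquad\sum_tp_t\sum_{i<t}\mathbb Ek_i\le\mathbb Ek.$$
Moreover, $e^h\mathbb Ew_{t+1}=\mathbb Ew_t-h\,\mathbb EG_t$ and $\mathbb Ew_0=0$. Hence $\sum_tp_t\mathbb EG_t=-\kappa\sum_tp_t\mathbb Ew_t$, that is, $\sum_tp_t\mathbb Eg_t=\mathbb Eg$. Together with (2.10), these relations give
$$(1-j\alpha)U+\langle\mathbb Eg,u'-u\rangle\le(1+j\alpha)V_\Sigma(u')+e_j+\Bigl(\theta d_{j-1}+\frac{A^2}{\tau_{j-1}}\Bigr)\mathbb Ek+\theta^j\beta\,\mathbb E\mathcal R.$$
Since $\theta\le1/(2\Lambda)$, the coefficient of $\mathbb Ek$ is at most $2A^2/\tau_{j-1}=d_j$. ∎

**Theorem 2.3.** *Algorithm 2.1 makes at most $\mathsf T(N,Q)$ gap queries in expectation. Its output satisfies $b\in\mathcal W$ and $|b|\le3AR$, and $\chi=0$ implies $b+z\in(1+2\delta)\mathcal K$. For every admissible pair $(b^*,Y)$,*
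$$d_{\rm KL}(z\,\|\,\gamma_s)+\frac N\delta\,\mathbb P(\chi=1)\le(1+\delta)\log\frac1{\gamma_s(Y)}+\delta N.\tag{2.13}$$

*Proof.* Apply Proposition 2.2 with $j=J$ and $u=u'=0$. We have $J\alpha=\delta/10$ and $e_J\le\delta N/4$. Since $\tau_{J-1}=\delta^5Q^{20}/4$, Lemma 2.1 gives $d_Jk\le\delta N/10$. Since $\mathbb ET=\theta^{-J}\ge NQ^{20}$, it also gives
$$\theta^J\beta\,\mathbb E\mathcal R\le\frac N{\delta^2}\Bigl(\frac{1}{\eta Q^{20}}\log\frac{3AR}{\eta r}+\frac{\delta^3}{20}\Bigr)\le\frac{\delta N}{10}.$$
Thus $(1-\delta/10)U\le(1+\delta/10)\log(1/\gamma_s(Y))+\delta N/2$, which implies (2.13).

The expected number of queries is
$$\theta^{-J}=NQ^{20}\Lambda\,(1600J^2/\delta^2)^J.$$
Here $J\le Q$, and both $\log\Lambda$ and $J\log Q$ are $O(\sqrt{\log N\log Q}+\log Q)$. ∎

## 3 Centering an Arbitrary Convex Body

We return to the body $K\subset\mathbb R^n$ of the introduction. Subsection 3.1 defines the quality of a center and proves two geometric lemmas. Subsection 3.2 describes the centering iteration, and Subsection 3.3 proves that it converges.

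### 3.1 The Deficiency of a Center

Fix an integer $M$ with $\max\{10,2L\}\le M\le n$. For $c$ in the interior of $K$, define
$$E(c)=K\cap\bigl(c-2M(K-c)\bigr),\qquad\Delta(c)=\log\frac{\operatorname{vol}K}{\operatorname{vol}E(c)}.$$
The body $E(c)$ is symmetric about $c$ up to a factor $2M$. The *deficiency* $\Delta(c)$ measures the volume lost in passing to it. It is small at the centroid by an inequality of Milman and Pajor [18], although we will not need this fact.

Call a point of the grid $\frac r{2\sqrt n}\mathbb Z^n$ *feasible* if it lies within distance $r/4$ of $\frac12K$. The origin is feasible, and there are at most $e^{nL}$ feasible points. Each satisfies $c+\frac r4B\subset E(c)$, and hence $0\le\Delta(c)\le nL$.

**Lemma 3.1.** *Let $x_1,\dots,x_M\in K$, and let $c$ be a grid point nearest to $\frac1{2M}\sum_lx_l$. Then $c$ is feasible and every $x_l$ belongs to $E(c)$.*

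*Proof.* Rounding moves a point by at most $r/4$, so $c$ is feasible. For a unit vector $v$, put $d(x)=\max_{y\in K}\langle v,y-x\rangle$. This function is affine, $1$-Lipschitz and nonnegative on $K$, and $d(0)\ge r$. Thus
$$d(c)\ge\frac r2+\frac{d(x_l)}{2M}-\frac r4\ge\frac{d(x_l)}{2M}.$$
It follows that $d\bigl(c+(c-x_l)/(2M)\bigr)\ge0$. As $v$ is arbitrary, $c+(c-x_l)/(2M)\in K$. ∎

The next lemma finds a set that has smaller deficiency than $E(c)$ and is roughly symmetric after a translation. The translation may be very large relative to $E(c)$, which is why Section 2 allows it to be free.

**Lemma 3.2.** *Let $c$ be feasible. There are $b^*\in\mathbb R^n$ and a convex set $Y\subset2RB$ such that*
$$b^*+Y\subset K-c,\qquad Y\subset11M^2\bigl((K-c)\cap(c-K)\bigr),$$
$$\log\frac{\operatorname{vol}K}{\operatorname{vol}Y}\le\Bigl(1-\frac1L\Bigr)\Delta(c)+\frac nM.$$

*Proof.* Let $F=E(c)-c$, and put
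$$\varphi(t)=\log\frac{\operatorname{vol}(K+tF)}{\operatorname{vol}(tF)}.$$
By Minkowski's theorem [22, Section 5.1], $\operatorname{vol}(K+tF)$ is a polynomial in $t$ with nonnegative coefficients. Hence $\varphi$ is convex as a function of $\log t$.

From $F\subset K-c$ we get $\varphi(M)\le\Delta(c)+n/M$. From $K\subset(4R/r)F$ we get $\varphi(e^LM)\le n/M$. By convexity, $t=eM$ satisfies
$$\varphi(t)\le(1-1/L)\Delta(c)+n/M.$$

The function $p\mapsto\operatorname{vol}(K\cap(p-tF))$ is supported on $K+tF$ and has integral $\operatorname{vol}K\cdot\operatorname{vol}(tF)$. So for some $p$ the set $K'=K\cap(p-tF)$ has volume at least $e^{-\varphi(t)}\operatorname{vol}K$.

Choose $p'\in K'$, and set $Y=K'-p'$ and $b^*=p'-c$. Then $b^*+Y\subset K-c$ and $Y\subset(K-K)\cap t(F-F)$. It remains to note that $F\subset2M((K-c)\cap(c-K))$ and $4Mt\le11M^2$. ∎

### 3.2 The Iterative Centering Scheme

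In Algorithm 2.1 the translation $b$ depends on $z$, so $b+z$ may have much less entropy than $z$. We limit this loss by sampling $M$ copies of the body with one common translation. The translation then has only $n$ of the $Mn$ degrees of freedom.

> **Algorithm 3.1 (Iterative centering scheme)**
>
> **Initialize** $c=0$. Repeat $\lceil L\log M\rceil$ times:
> 1. Run Algorithm 2.1 on $\mathcal K=(K-c)^M\subset\mathbb R^{Mn}$, with radii $r/4$ and $2\sqrt MR$. Use $s=2\sqrt MR$, $A=11M^2$, $\delta=1/M$, and the diagonal subspace $\mathcal W$. Write the output as $z=(z_1,\dots,z_M)$, $b=(b_0,\dots,b_0)$ and $\chi$.
> 2. If $\chi=1$, set $c^+=0$. Otherwise form the points $x_l=c+(b_0+z_l)/(1+2\delta)\in K$, and let $c^+$ be a grid point nearest to $\frac1{2M}\sum_lx_l$.
> 3. Replace $c$ by $c^+$.
>
> **Output** $c$.

### 3.3 Convergence of the Centering Scheme

**Theorem 3.3.** *Algorithm 3.1 makes at most $\mathsf T(n,M)$ separation queries in expectation. It returns a feasible point $c$ with*
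$$\mathbb E\,\Delta(c)\le12nL^2/M.$$

*Proof.* A gap query for $\mathcal K$ costs at most $M$ separation queries for $K$. Also $N=Mn$ and $Q\le M^{O(1)}$. The query bound therefore follows from Theorem 2.3.

Consider one iteration, conditionally on its feasible input $c$. Put
$$V_0=\frac N2\log(2\pi s^2)-M\log\operatorname{vol}K.$$
Since $(2r/\sqrt n)^n\le\operatorname{vol}K\le(2R)^n$ and $M\le n$, we have $0\le V_0\le NL$. Take $b^*$ and $Y$ from Lemma 3.2. The pair $((b^*,\dots,b^*),Y^M)$ is admissible, and $Y^M\subset sB$. Hence $V=-\log\gamma_s(Y^M)$ satisfies
$$V\le V_0+M(1-1/L)\Delta(c)+n+\tfrac12\le3NL.\tag{3.1}$$

We next show that few values of $z$ can lead to a poor center. For feasible $p$, let
$$Z(p)=\Bigl\{z:\ \text{for some }|b_0|\le6AR,\ \ c+\frac{b_0+z_l}{1+2\delta}\in E(p)\text{ for all }l\Bigr\}.$$
By Lemma 3.1, $\chi=0$ implies $z\in Z(c^+)$. The ball $6ARB$ has a $(\delta r/4)$-net with at most $(49AR/(\delta r))^n\le e^{3nL}$ points. Moreover,
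$$E(p)+\tfrac{\delta r}4B\subset p+(1+\delta)(E(p)-p).$$
Replacing $b_0$ by a net point, we find
$$\operatorname{vol}Z(p)\le e^{3nL}\,e^{3\delta N}\,(\operatorname{vol}K)^M\,e^{-M\Delta(p)}.$$

Let $\Psi(z)$ be the largest value of $V_0+M\Delta(p)$ over feasible $p$ with $z\in Z(p)$. Set $\Psi(z)=0$ if there is no such $p$. The density of $\gamma_s$ is at most $(2\pi s^2)^{-N/2}$, so summing over $p$ gives
$$\mathbb E_{\gamma_s}e^\Psi\le1+e^{4nL+3n}\le e^{6nL}.$$

If $\chi=0$, then $V_0+M\Delta(c^+)\le\Psi(z)$. If $\chi=1$, then $V_0+M\Delta(c^+)\le2NL\le N/\delta$. Since $\Psi\ge0$, (F1) and Theorem 2.3 yield
$$V_0+M\,\mathbb E\Delta(c^+)\le d_{\rm KL}(z\|\gamma_s)+6nL+\frac N\delta\mathbb P(\chi=1)\le(1+\delta)V+n+6nL.$$
Substituting (3.1) and using $\delta V\le3nL$, we obtain
$$\mathbb E\,\Delta(c^+)\le\Bigl(1-\frac1L\Bigr)\Delta(c)+\frac{11nL}M.$$
We start from $\Delta(0)\le nL$. After $\lceil L\log M\rceil$ iterations, the expected deficiency is at most $nL/M+11nL^2/M$. ∎

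## 4 Volume Estimation

Subsection 4.1 combines the two schemes to prove the main theorem. Subsection 4.2 gives the lower bound, and Subsection 4.3 gives two consequences.

### 4.1 Upper Bound

**Theorem 4.1.** *Let $rB\subset K\subset RB$ be a convex body in $\mathbb R^n$, and let $0<\varepsilon\le1/2$. There is a randomized algorithm that makes at most $\mathsf T(n,L/\varepsilon)$ separation queries and, with probability at least $4/5$, estimates $\operatorname{vrad}(K)$ within a factor $e^\varepsilon$.*

*Proof.* If $n<(L/\varepsilon)^{20}$, a classical volume algorithm [9, 12] uses $(L/\varepsilon)^{O(1)}$ queries, which is within the bound. Assume therefore that $n\ge(L/\varepsilon)^{20}$.

*Centering.* Run Algorithm 3.1 with $M=\lceil480L^2/\varepsilon\rceil$. By Theorem 3.3 and Markov's inequality, $\Delta(c)\le\varepsilon n/2$ with probability at least $19/20$. It remains to estimate $\log\operatorname{vol}F$ within $\varepsilon n/2$, where $F=E(c)-c$. We have
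$$\tfrac r4B\subset F\subset2RB,\qquad F\subset2M(F\cap-F).$$
A separation query for $F$ costs two queries for $K$.

*Annealing.* Set
$$\zeta=\frac\varepsilon{64L},\qquad\delta=\frac{\zeta^3}{1000L^2},\qquad F^+=(1+2\delta)F,\qquad\mathcal Z(\lambda)=\int_{F^+}e^{-\lambda|x|^2/2}dx.$$
Let $\lambda_i=(1+\zeta)^i/(4R^2)$, and let $I$ be the first index with $\lambda_I\ge32n/r^2$. Then $I\le6L/\zeta$. At the two ends of the schedule,
$$\bigl|\log\mathcal Z(\lambda_0)-\log\operatorname{vol}F^+\bigr|\le1,\qquad\Bigl|\log\mathcal Z(\lambda_I)-\frac n2\log\frac{2\pi}{\lambda_I}\Bigr|\le1.$$
The second bound holds because the last Gaussian gives mass at least $1/2$ to $\frac r4B$. By a change of scale, the increments $D_i=\log\mathcal Z(\lambda_i)-\log\mathcal Z(\lambda_{i+1})$ lie in $[0,n\zeta/2]$ for every integer $i$.

For $0\le i<I$, run Algorithm 2.1 on $F$ with $\mathcal W=\{0\}$, $A=2M$, the above $\delta$, and $s_i=\lambda_i^{-1/2}$. Call the resulting point $x_i$, and put $X_i=\zeta\lambda_i|x_i|^2/2$. Our estimate of $\log\operatorname{vol}F$ is
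$$\frac n2\log\frac{2\pi}{\lambda_I}+\sum_{i=0}^{I-1}X_i.\tag{4.1}$$

*Accuracy.* Let $\pi_i$ be $\gamma_{s_i}$ conditioned on $F^+$. If $x_i$ had law $\pi_i$, then $\mathbb Ee^{-X_i}=e^{-D_i}$ and $\mathbb Ee^{X_i/(1+\zeta)}=e^{D_{i-1}}$. Put $u=n\zeta^2$. By Markov's inequality,
$$D_i-u\le X_i\le(1+\zeta)(D_{i-1}+u)\tag{4.2}$$
holds for $x_i\in F^+\setminus\mathcal B_i$, where $\mathcal B_i\subset F^+$ and $\pi_i(\mathcal B_i)\le2e^{-u}$.

We transfer this to the actual law of $x_i$. Let $V=-\log\gamma_{s_i}(F)$ and $V^+=-\log\gamma_{s_i}(F^+)$. Then
$$V-2\delta n\le V^+\le V\le2nL.$$
The function $\Psi=V^+\mathbf 1_{F^+}+u\mathbf 1_{\mathcal B_i}$ satisfies $\mathbb E_{\gamma_{s_i}}e^\Psi\le4$. Combine (F1) with (2.13) for the admissible pair $(0,F)$ to get
$$u\,\mathbb P(x_i\in\mathcal B_i)+\Bigl(\frac n\delta-V^+\Bigr)\mathbb P(x_i\notin F^+)\le\delta V+3\delta n+\log4\le4\delta nL+2.$$
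Since $n/\delta-V^+\ge u$, the probability that (4.2) fails for some $i$ is at most
$$\frac{I(4\delta nL+2)}{u}\le\frac{24\delta L^2}{\zeta^3}+\frac{12L}{n\zeta^3}\le\frac1{20}.$$

If (4.2) holds for all $i$, then summing and using $\sum_iD_i\le3nL$ gives
$$\Bigl|\sum_iX_i-\sum_iD_i\Bigr|\le16nL\zeta=\frac{\varepsilon n}4.$$
The error of (4.1) is then at most $\varepsilon n/4+2+2\delta n\le\varepsilon n/2$.

*Cost.* The quantities $M$, $I$ and $Q$ are polynomial in $L/\varepsilon$, so the expected number of queries is at most $\mathsf T(n,L/\varepsilon)$. Stopping at ten times this bound adds at most $1/10$ to the failure probability. ∎

### 4.2 Lower Bound

**Proposition 4.2.** *Let $n$ be sufficiently large and $\Gamma\ge1$. Suppose that a randomized algorithm estimates the volume radius within a factor $\Gamma$, with probability at least $3/4$, for all convex bodies with $R/r\le4\Gamma^4n^{5/2}$. Then it makes more than $n/8$ separation queries in the worst case.*

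*Proof.* Let $m=\lfloor n/2\rfloor$, draw independent $v_1,\dots,v_m\sim\gamma$, and put
$$K_t=\{x:\ |x|\le t,\ \ |\langle v_i,x\rangle|\le1\text{ for all }i\}.$$
Take $t_1=n^2$ and $t_2=2\Gamma^4n^2$. With probability $1-o(1)$, both bodies are valid inputs with $r=1/(2\sqrt n)$ and $R=t_2$. Stretching the orthogonal complement of the $v_i$ by $t_2/t_1$ maps $K_{t_1}$ into $K_{t_2}$. Their volume radii therefore differ by a factor larger than $\Gamma^2$, and no answer is correct for both.

Let the oracle return $\pm v_i$ for the first violated slab. If no slab is violated, it returns $x$ when $|x|>t$, and accepts otherwise. The two oracles agree until the algorithm queries a point that lies in all slabs and has norm greater than $n^2$.

Fix the randomness of an algorithm that makes $T\le n/8$ queries. Before such a point is queried, each answer is an acceptance or a signed index. There are at most $T(n+1)^T$ sequences of fewer than $T$ such answers. For a fixed sequence, the next query is a function of the vectors named in it. At least $n/4$ other vectors are independent of this query. If its norm exceeds $n^2$, it lies in all their slabs with probability at most $n^{-n/2}$.

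The two runs thus agree except with probability $T(n+1)^Tn^{-n/2}=o(1)$. Their success probabilities sum to at most $1+o(1)$, which contradicts the assumption. ∎

### 4.3 Membership Oracles and Log-concave Integrals

**Corollary 4.3.** *The estimate in Theorem 4.1 can be obtained, with probability at least $3/4$, from $n\,\mathsf T(n,L/\varepsilon)$ membership queries.*

*Proof.* The classical algorithms used for small $n$ need only membership queries. It therefore suffices to implement gap queries. Lee, Sidford and Vempala [15, Section 3] give the following procedure, for $0<\sigma<r/2$. It uses $O(N\log(NR/\sigma))$ membership queries and fails with probability at most $\sigma/R$. At a point $x'$, it either asserts that $x'\in\mathcal K+\sigma B$, or returns a unit vector $v$ with $\langle v,y\rangle\le\langle v,x'\rangle+\sigma$ whenever $y+\sigma B\subset\mathcal K$.

Apply it at $x'=x/(1+3\delta/2)$ with $\sigma\le\delta r/20$. In the first case $x\in(1+2\delta)\mathcal K$. In the second case, $(1-\sigma/r)\mathcal K+\sigma B\subset\mathcal K$ gives
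$$\langle v,x'\rangle\ge(1-2\sigma/r)\max_{y\in\mathcal K}\langle v,y\rangle,$$
so $a=(1+\delta)v/\langle v,x\rangle$ satisfies (2.1). Finally, take $\sigma$ small enough that the total failure probability is at most $1/20$. This costs only a logarithmic factor. ∎

**Corollary 4.4.** *Let $f$ be convex near $K$, with $|f|\le\Phi$ on $K$, and suppose that an oracle returns its values and subgradients. Put $L'=L+\log((2+\Phi)/\varepsilon)$. Then $\log\int_Ke^{-f}$ can be estimated within $\varepsilon n$, with probability at least $3/4$, using $\mathsf T(n,L'/\varepsilon)$ queries to the two oracles.*

*Proof.* Let $\omega=\varepsilon n/4$. If $\omega\ge2\Phi$, it suffices to estimate $\operatorname{vol}K$. Otherwise, a cutting-plane method [19, 25] finds $\hat x\in K$ with $f(\hat x)\le\min_Kf+\omega$ in $O(nL')$ queries.

For $j\ge1$, the set $K_j=\{x\in K:f(x)\le f(\hat x)+j\omega\}$ has a separation oracle. It contains $\hat x+\frac\omega{2\Phi}(K-\hat x)$, and hence a known ball. The layer-cake formula places the integral between $\mathcal S$ and $e^{2\omega}\mathcal S$, where
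$$\mathcal S=e^{-f(\hat x)}(1-e^{-\omega})\sum_{j\ge1}e^{-j\omega}\operatorname{vol}K_j.$$
Since $\operatorname{vol}K_j\le(2\Phi/\omega)^n\operatorname{vol}K_1$, keeping the first $O(L'/\varepsilon)$ terms changes $\mathcal S$ by a factor of at most $e^\omega$. Estimate each of these volumes within a factor $e^\omega$ by Theorem 4.1, taking medians of $O(\log(L'/\varepsilon))$ runs. The total error in the logarithm is at most $4\omega$. ∎

## 5 Conclusion and Future Directions

For fixed accuracy and polynomially bounded $R/r$, estimating the volume radius of a convex body takes $n^{1+o(1)}$ separation queries, and the exponent is optimal. It is the same exponent as for convex optimization. The algorithm never estimates the covariance of the body, and it finds its own center. Several questions remain.

- The factor $\exp(O(\sqrt{\log n\log\log n}))$ comes from nesting the Langevin loops. We do not know whether it can be made polylogarithmic.
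- We have not optimized the dependence on $\varepsilon$. Our bounds do not improve on known algorithms when $\varepsilon$ is of order $1/n$, which corresponds to estimating the volume itself.
- We have only counted queries. The mean of $\rho$ involves no queries, but it is a high-dimensional integral. An explicit update for the translation would be needed for a comparably small arithmetic cost.
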